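\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\Int}{\mathbb{Z}}
\newcommand{\Real}{\mathbb{R}}
\newcommand{\Com}{\mathbb{C}}
\newcommand{\Hilbert}{\mathcal{H}}
\newcommand{\conf}{\mathcal{I}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}{Proposition}
\newtheorem{Theorem}{Theorem}

\begin{document}
\title{\textbf{\Large
Proof of the string hypothesis\\
for the attractive Bose gas on a circle}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove that, at any density and on any sufficiently long circle,
the Bethe roots of every state of the attractive Lieb--Liniger gas
form strings up to exponentially small errors.
Each set of Bethe--Takahashi quantum numbers occurs exactly once.
\end{abstract}

\section{Introduction}

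Bethe~\cite{Bethe} noticed that the complex solutions of his equations
tend to form \emph{strings}, that is, equidistant vertical chains
symmetric about the real axis.
The \emph{string hypothesis}, in the form given to it by
Takahashi~\cite{Tak1,Tak2}, asserts that in a large volume
all solutions have this shape up to exponentially small errors,
and that they are enumerated by fermionic quantum numbers
attached to the strings.
It underlies the thermodynamics of integrable models with bound states.
It cannot be taken for granted: for the Heisenberg chain it fails
already for two overturned spins~\cite{EKS}.
(For the XXZ chain, see the recent preprint~\cite{XXZ}.)

The basic continuous model with strings is the Bose gas of
Lieb and Liniger~\cite{LL} with attractive interaction.
Here the hypothesis is used to compute correlation functions
at a fixed number of particles~\cite{CC}
and stationary states at positive density~\cite{PCE}.
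The rigorous results closest to it are of two kinds.
On the whole line the strings are exact~\cite{McGuire}
and give a complete system~\cite{Oxford,HO,PS}.
On a circle with \emph{repulsive} interaction there are no strings,
the roots are found by convexity~\cite{YY},
and the eigenfunctions are complete~\cite{Dorlas};
see~\cite{EOS,Emsiz,Plancherel} for other root systems.
The attractive gas on a circle is singled out as open in~\cite{vD}.
It has been studied for three particles~\cite{MS}
and numerically~\cite{SDD}, but we know of no proof of the hypothesis
for a general number of particles, even if this number is kept fixed.
Our aim is to prove it at every density.

The starting point is an idea of Krej\v{c}i\v{r}\'{\i}k,
B\'{\i}la and Znojil~\cite{KBZ}.
In their study of a $\mathcal{PT}$-symmetric Laplacian on an interval,
a Robin condition is absorbed into a factor $1+i\alpha J$,
where $J$ is a Volterra operator.
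This turns an operator defined by a series over eigenfunctions
into a closed expression, on which symmetry,
boundary conditions and the relation to the Hamiltonian
can be checked directly.
The Bose gas is also a Robin Laplacian.
With one Volterra factor for each mirror
we obtain its conserved charges in closed form,
without any knowledge of the roots.
This lets us follow every state to the dilute limit, and back.

We consider $N$ bosons on $\Real/L\Int$ with the Hamiltonian
$$
  H=-\sum_{j}\partial_j^2-2\kappa\sum_{j<l}\delta(x_j-x_l)\,,
  \qquad \kappa>0 \,.
$$
A polynomial $Q(u)=\prod_{j=1}^N(u-k_j)$ is called a
\emph{Bethe polynomial} if
\begin{equation}\label{Baxter}
  t(u):=\frac{Q(u-i\kappa)+e^{iuL}\,Q(u+i\kappa)}{Q(u)}
\end{equation}
is entire. For distinct roots this is Baxter's form~\cite{Baxter}
of the Bethe equations
$$
  e^{ik_jL}\prod_{l\neq j}(k_j-k_l+i\kappa)
  =\prod_{l\neq j}(k_j-k_l-i\kappa)\,.
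$$
The corresponding wave function is given,
for $x_1<\dots<x_N<x_1+L$, by
\begin{equation}\label{wave}
  \phi_Q(x):=\frac{1}{N!}\sum_{\sigma\in S_N}\,
  \prod_{j<l}\frac{k_{\sigma l}-k_{\sigma j}+i\kappa}
                  {k_{\sigma l}-k_{\sigma j}}\,
  \exp\Big(i\sum_j k_{\sigma j}x_j\Big) ,
\end{equation}
extended to multiple roots by continuity. Its energy is $\sum k_j^2$.
By scaling we may put $\kappa=1$, so that $L$ stands for~$\kappa L$.
We do so everywhere except in Sections~\ref{Sec.H} and~\ref{Sec.spectrum}.

A \emph{configuration} is a set $\conf=\{(n_a,I_a)\}$ of distinct pairs,
where the \emph{lengths}~$n_a$ are positive integers with sum~$N$ and
$$
  I_a\in\Int+\tfrac12(M_{n_a}-1)\,,
  \qquad M_n:=\#\{a \mid n_a=n\}\,.
$$
Given \emph{centres} $\lambda=(\lambda_a)$, the ideal strings are the roots of
$$
  Q^\lambda(u):=\prod_a\prod_{j=1}^{n_a}
  \Big(u-\lambda_a-i\big(\tfrac{n_a+1}{2}-j\big)\Big) .
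$$
Put $\theta_0:=0$, $\theta_p(x):=2\arctan(2x/p)$ for $p\geq1$, and
\begin{align*}
  \Theta_{nm}&:=\theta_{|n-m|}+2\theta_{|n-m|+2}+\dots
  +2\theta_{n+m-2}+\theta_{n+m}\,,\\
  Z_n^\lambda(x)&:=nLx-\sum_b\Theta_{nn_b}(x-\lambda_b)\,.
\end{align*}
The \emph{Bethe--Takahashi equations} of~$\conf$ are
\begin{equation}\label{BT}
  \mathcal{Z}_a(\lambda):=Z^\lambda_{n_a}(\lambda_a)=2\pi I_a
  \qquad\mbox{for all } a\,.
\end{equation}
We call a real solution \emph{regular} if all the counting functions
$Z_n^\lambda$, $n\geq1$, have positive derivative on~$\Real$.
Finally, $\dist(Q,\tilde Q)$ denotes the least~$\delta$ for which
the roots of~$Q$ and~$\tilde Q$, counted with multiplicity,
can be paired off at distances at most~$\delta$.

\begin{Theorem}\label{Thm}
For every $D>0$ there are $\gamma>0$ and $L_0>0$
such that the following holds whenever
\begin{equation}\label{hypothesis}
  L\geq L_0 \qquad\mbox{and}\qquad N\leq DL \,.
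\end{equation}
For each configuration~$\conf$, the equations~(\ref{BT})
have exactly one regular solution~$\lambda(\conf)$.
There is a bijection $\conf\mapsto Q_\conf$ from the configurations
onto the Bethe polynomials of degree~$N$ such that
\begin{equation}\label{main}
  \dist\big(Q_\conf,Q^{\lambda(\conf)}\big)\leq e^{-\gamma L}
  \qquad\mbox{for all } \conf \,.
\end{equation}
The functions $\phi_{Q_\conf}$ form an orthogonal basis
of eigenfunctions of~$H$.
\end{Theorem}

The density bound~$D$ is arbitrary.
There is no restriction on the energy or on the lengths of the strings,
and strings of different lengths may have the same centre.

Section~\ref{Sec.H} contains the closed formula for the charges.
In Section~\ref{Sec.spectrum} we deduce that the Bethe polynomials
are real, describe all states,
and lie on disjoint continuous branches as $L$ varies.
These two sections are preparatory.
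The main observation is made in Section~\ref{Sec.ideal}:
the unoccupied quantum numbers stabilize the strings at any density.
It is used in Section~\ref{Sec.dev} to show that a branch
cannot move away from a family of ideal strings.
In Section~\ref{Sec.dilute} we identify the branches as $L\to\infty$
and prove Theorem~\ref{Thm}.
Section~\ref{Sec.end} comments on the hypotheses.
The case $N=1$ being trivial, we assume $N\geq2$.

\section{The Hamiltonian}\label{Sec.H}

Let $P:=\{x_1<\dots<x_N<x_1+L\}\subset\Real^N$ and
$\tau x:=(x_2,\dots,x_N,x_1+L)$.
Symmetric periodic functions are identified with $\tau$-invariant
functions on~$P$, so our Hilbert space is
$\Hilbert:=L^2(P/\langle\tau\rangle)$.
The operator~$H$ is associated with the form
$$
  \int_{P/\langle\tau\rangle}|\nabla\psi|^2
  -\frac{\kappa}{\sqrt2}\int_{\partial P/\langle\tau\rangle}|\psi|^2
$$
on the Sobolev space~$W^{1,2}$.
By the trace inequality, the boundary term is relatively bounded
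with relative bound zero.
Hence $H$ is self-adjoint, has compact resolvent,
and depends on~$\kappa$ as a holomorphic family of type~(B)
\cite[Sec.~VII.4]{Kato}.

Let $W$ be the group generated by the reflections in the \emph{mirrors}
$x_j-x_l=mL$, $m\in\Int$.
It acts simply transitively on the chambers cut out by the mirrors,
and $P$ is one of these chambers.
For a mirror~$Y$ let $\nu_Y=\pm(e_j-e_l)$ be the normal
pointing away from~$P$.
The boundary condition on a wall~$Y$ of~$P$ is
$(\partial_{\nu_Y}-\kappa)\psi=0$.
Let $\mathcal{S}$ be the space of real-analytic $\tau$-invariant
functions~$f$ on~$\Real^N$ such that, for each wall~$Y$ of~$P$,
\begin{equation}\label{odd}
  (\partial_{\nu_Y}-\kappa)f
  \quad\mbox{is odd under the reflection in } Y .
\end{equation}
By Green's formula, $f|_P$ then belongs to the domain of~$H$,
which acts on it as $-\Delta$.
The space $\mathcal{S}$ is invariant under $p(-i\nabla)$
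for every symmetric polynomial~$p$.

We introduce the Volterra operators
$$
  (J_Yf)(x):=\int_0^\infty e^{\kappa t}f(x-t\nu_Y)\,dt\,,
  \qquad
  (\partial_{\nu_Y}-\kappa)(1+2\kappa J_Y)=\partial_{\nu_Y}+\kappa\,.
$$
Extend $\psi\in\Hilbert$ by zero outside~$P$,
write $w\psi:=\psi\circ w^{-1}$, and set
\begin{equation}\label{E}
  \mathcal{E}\psi:=\sum_{w\in W}\mathcal{E}_w\psi\,,
  \qquad
  \mathcal{E}_w\psi:=\prod_{Y\in S(w)}(1+2\kappa J_Y)\;w\psi\,,
\end{equation}
where $S(w)$ is the set of mirrors separating $P$ from~$wP$.

\begin{Lemma}\label{Lem.E}
The sum~(\ref{E}) is locally finite, and the $L^2$ norm of
$\mathcal{E}\psi$ over the unit ball about~$x$ is at most
$Ce^{C|x|}\|\psi\|$, locally uniformly in $\kappa\in\Com$.
The function $\mathcal{E}\psi$ is $\tau$-invariant,
equals~$\psi$ on~$P$, and satisfies~(\ref{odd}) as a distribution.
\end{Lemma}
\begin{proof}
By the definition of $S(w)$,
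\begin{equation}\label{sep}
  (wy-x)\cdot\nu_Y>0
  \qquad\mbox{for}\quad x,y\in P,\ Y\in S(w)\,.
\end{equation}
The term $\mathcal{E}_w\psi$ is carried by the points
$x=wy+\sum t_Y\nu_Y$ with $y\in P$ and $t_Y\geq0$.
If such a point lay in~$P$, the scalar product with $wy-x$
would give $x=wy$ by~(\ref{sep}), and so $w=1$.
Thus $\mathcal{E}\psi=\psi$ on~$P$.

Fix $o\in P$ and put $z:=wo-o$, so that $\sum z_j=0$.
Let $e$ be the vector whose entries are $j-(N+1)/2$, $j=1,\dots,N$,
arranged in the same order as the entries of~$z$.
Then $e\cdot z=\frac12\sum_{j<l}|z_j-z_l|\geq c|z|$,
and $e\cdot\nu_Y\geq1$ for $Y\in S(w)$ by~(\ref{sep}).
Since $P$ is bounded modulo $(1,\dots,1)$, the points above satisfy
$$
  |z|+\sum t_Y\leq C(1+|x|)\,.
$$
Hence only polynomially many~$w$ contribute near~$x$,
and each has $\#S(w)\leq C(1+|x|)$.
The product in~(\ref{E}) is a convolution with a measure~$\mu_w$,
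and the part of it with $\sum t_Y\leq T$ has total variation at most
$e^{(1+|\kappa|)T}(1+2|\kappa|)^{\#S(w)}$.
This gives the bound.

Invariance under~$\tau$ holds because $\tau$ preserves~$P$
and permutes the mirrors.
Let $r$ be the reflection in a wall~$Y$.
The group $W$ splits into pairs $\{w,rw\}$ with $Y\notin S(w)$,
for which $S(rw)=\{Y\}\cup rS(w)$ and
$\mathcal{E}_{rw}=(1+2\kappa J_Y)\,r\,\mathcal{E}_w$. Therefore
$$
  (\partial_{\nu_Y}-\kappa)(\mathcal{E}_w+\mathcal{E}_{rw})\psi
  =(1-r)(\partial_{\nu_Y}-\kappa)\,\mathcal{E}_w\psi\,,
$$
which is odd.
\end{proof}

Let $e^{t\Delta}$ be the convolution with the heat kernel of~$\Real^N$.
By Lemma~\ref{Lem.E}, $e^{t\Delta}\mathcal{E}\psi\in\mathcal{S}$ for $t>0$.
Its restriction to~$P$ solves $\dot\psi_t=-H\psi_t$
and tends to~$\psi$ as $t\to0$, so it equals $e^{-tH}\psi$.
For a real symmetric polynomial~$p$ we define
\begin{equation}\label{charges}
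  C_p\psi:=\big(p(-i\nabla)\,e^{\Delta}\mathcal{E}\psi\big)\big|_P\,.
\end{equation}
The kernel of this operator on $P\times P$ is
$$
  K(x,y)=\sum_{w\in W}\int g(x-wy-z)\,\mu_w(dz)\,,
$$
where $g$ is a polynomial multiple of a Gaussian,
is invariant under permutations, and satisfies $g(-x)=\overline{g(x)}$.
If $\dot w$ is the linear part of~$w$, then $S(w^{-1})=w^{-1}S(w)$ and
$\nu_{w^{-1}Y}=-\dot w^{-1}\nu_Y$ for $Y\in S(w)$.
So $z\mapsto-\dot w^{-1}z$ carries $\mu_w$ to~$\mu_{w^{-1}}$,
and $K(x,y)=\overline{K(y,x)}$ for real~$\kappa$.
Also $K(\tau x,\tau y)=K(x,y)$. We have proved:

\begin{Proposition}\label{Prop.charges}
The operators~(\ref{charges}) are bounded in~$\Hilbert$,
holomorphic in~$\kappa$, and self-adjoint for real~$\kappa$.
Moreover, $C_1=e^{-H}$.
\end{Proposition}

Formula~(\ref{E}) is related to the integral-reflection operators
of Gutkin and Sutherland~\cite{GS,EOS}
and to the formulae for the propagator on the line in~\cite{TW,PS}.

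\section{The spectrum}\label{Sec.spectrum}

If $H\psi=E\psi$, then $\psi$ is the restriction of
$e^Ee^\Delta\mathcal{E}\psi\in\mathcal{S}$.
The commuting operators $p(-i\nabla)$ therefore act on each eigenspace,
where they coincide with the self-adjoint operators $e^EC_p$.
Hence $\Hilbert$ has an orthogonal basis of functions
$f\in\mathcal{S}$ satisfying
\begin{equation}\label{joint}
  p(-i\nabla)f=p(k_1,\dots,k_N)\,f
  \qquad\mbox{for all symmetric } p \,.
\end{equation}
For any non-zero $f\in\mathcal{S}$ satisfying~(\ref{joint}),
the polynomial $Q(u)=\prod(u-k_j)$ has real coefficients.

The function~(\ref{wave}) is entire in~$x$ and in the coefficients of~$Q$,
and $\phi_Q(0)=1$. It satisfies~(\ref{joint}).
Pairing the terms which differ by a transposition,
we see that it satisfies~(\ref{odd}) for the walls $x_j=x_{j+1}$.
These properties determine it.
Indeed, let $f\neq0$ have them, except that $f(0)=0$,
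and let $f_m$ be its lowest homogeneous Taylor term.
By~(\ref{odd}), $f_m$ is symmetric.
By~(\ref{joint}), $p(\nabla)f_m=0$ for all homogeneous symmetric~$p$
of positive degree. The choice $p=\overline{f_m}$ gives $f_m=0$,
a contradiction.

Since $\tau$ permutes the walls cyclically,
$\phi_Q\in\mathcal{S}$ if and only if $\phi_Q$ is $\tau$-invariant.
Put $Q^{[u]}(v):=(Q(v)-Q(u))/(v-u)$.
Grouping the terms of~(\ref{wave}) according to the root
which multiplies~$x_1$, we find
$$
  \phi_Q(\tau x)-\phi_Q(x)
  =-\frac{1}{2\pi N\kappa}\oint t(u)\,e^{iux_1}\,
  \phi_{Q^{[u]}}(x_2,\dots,x_N)\,du\,,
$$
with a contour enclosing all roots.
This holds first for simple roots, and then in general by continuity.
The right hand side vanishes if $t$ is entire.
The converse follows on taking $x_2=\dots=x_N=0$ and varying~$x_1$.

It remains to vary~$\kappa$.
Fix $\kappa_0>0$ and a real~$E_0$ outside the spectrum of $H(\kappa_0)$.
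Near~$\kappa_0$, the spectral subspace below~$E_0$
and the operators $e^HC_p$ on it are analytic in~$\kappa$.
For a suitable~$p$ this operator has simple eigenvalues at~$\kappa_0$.
So, near~$\kappa_0$, the Bethe polynomials of energy below~$E_0$
form finitely many disjoint analytic curves.
Along such a curve, the Feynman--Hellmann formula
and the trace inequality give $|dE/d\kappa|\leq C(1+|E|)$,
locally uniformly in~$\kappa$.
The energy thus stays bounded on bounded intervals,
and each curve extends to all $\kappa>0$.
After rescaling to $\kappa=1$ we arrive at:

\begin{Proposition}\label{Prop.spectrum}
Bethe polynomials have real coefficients,
and their wave functions form an orthogonal basis of eigenfunctions of~$H$.
For fixed~$N$, the set of Bethe polynomials is a disjoint union
of continuous \emph{branches} $L\mapsto Q(L)$,
each defined for all $L>0$.
\end{Proposition}

\section{The ideal strings}\label{Sec.ideal}

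In this section and the next we assume~(\ref{hypothesis}),
with $L_0$ as large as needed.
Constants depend only on~$D$.
A quantity is \emph{negligible} if it is bounded by $e^{-cL}$
for such a constant $c>0$.

For a monic polynomial~$Q$ let
$$
  \fa(u):=e^{iuL}\,\frac{Q(u+i)}{Q(u-i)}\,.
$$
A subscript on $Q$, $t$ or~$\fa$ will denote an imaginary shift,
as in $Q_y(u):=Q(u+iy)$. For $n=2s+1$ we put
$$
  F^{(n)}:=\fa_s\,\fa_{s-1}\cdots\fa_{-s}
  =e^{inuL}\,\frac{Q_s\,Q_{s+1}}{Q_{-s}\,Q_{-s-1}}\,.
$$
For $Q=Q^\lambda$ the products telescope.
In terms of $\chi_p(u):=(u+ip/2)/(u-ip/2)$,
which equals $-e^{-i\theta_p(u)}$ for $p\geq1$, we obtain
\begin{equation}\label{ideal}
  \fa^\lambda(u)=e^{iuL}\prod_b
  (\chi_{n_b+1}\chi_{n_b-1})(u-\lambda_b)\,,
  \qquad
  F^{(n),\lambda}=(-1)^{M_n}e^{iZ_n^\lambda}\,.
\end{equation}
The functions $\Theta_{nm}$ are holomorphic for $|\Im u|<1/2$,
with $|\Theta_{nm}'|\leq C\min(n,m)$ for $|\Im u|\leq1/4$.
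On the real axis,
\begin{equation}\label{crude}
  0\leq\Theta_{nm}'\leq8\min(n,m)\,,\qquad
  |\Theta_{nm}''|\leq C\,,\qquad
  nL-8N\leq Z_n'\leq nL\,.
\end{equation}
Here and below the centres are real and $Z_n=Z_n^\lambda$.
The Jacobian of~$\mathcal{Z}$ is the symmetric matrix
$$
  G_{ab}=\delta_{ab}\,Z_{n_a}'(\lambda_a)
  +\Theta_{n_an_b}'(\lambda_a-\lambda_b)\,.
$$
Diagonal dominance gives $G\geq L-16N$,
which is useful only at low density.

To go further we use the \emph{hole measures}
$$
  \sigma_n:=\frac{Z_n'(x)}{2\pi}\,dx-\sum_{n_a=n}\delta_{\lambda_a}
  \quad(n\geq1)\,,\qquad \sigma_0:=0\,,
$$
and three positive even functions, decreasing on $(0,\infty)$:
$$
  f_1(x):=\frac{1}{2\cosh\pi x}\,,\qquad
  f_2(x):=\frac{4x}{\sinh2\pi x}\,,\qquad
  f_3(x):=\log\coth\frac{\pi|x|}{2}\,.
$$
Their Fourier transforms $\hat f(\omega)=\int f(x)e^{i\omega x}dx$ are
$$
  \hat f_1=\frac{1}{2\cosh(\omega/2)}\,,\qquad
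  \hat f_2=\frac{1}{1+\cosh(\omega/2)}\,,\qquad
  \hat f_3=\frac{\pi}{\omega}\tanh\frac{\omega}{2}\,.
$$
The first identity below is a finite-volume version
of Takahashi's decoupled equations for the densities~\cite{Tak1}.

\begin{Lemma}\label{Lem.holes}
For any real centres, $n\geq1$ and real vector~$\xi$,
\begin{align}
  Z_n'&=2\pi\,f_1*(\sigma_{n-1}+\sigma_{n+1})\,,\label{id1}\\
  -\log|\fa^\lambda_{n/2}|&=f_3*(\sigma_{n-1}+\sigma_{n+1})
  \qquad\mbox{on } \Real\setminus\{\lambda_a\}\,,\label{id2}\\
  \sum_{a,b}G_{ab}\,\xi_a\xi_b&\geq\pi\sum_a\xi_a^2\;
  f_2*(\sigma_{n_a-1}+2\sigma_{n_a}+\sigma_{n_a+1})(\lambda_a)\,.
  \label{id3}
\end{align}
\end{Lemma}
\begin{proof}
Let $A_{nm}:=\delta_{nm}\delta_0+\Theta_{nm}'dx/2\pi$ and $A_{0m}:=0$,
so that
\begin{equation}\label{sigma}
  \sigma_n=\frac{nL}{2\pi}\,dx-\sum_bA_{nn_b}(\cdot-\lambda_b)\,.
\end{equation}
Put $q:=e^{-|\omega|/2}$.
The transform of $\theta_p'/2\pi$ is $q^p$ for $p\geq1$, whence
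\begin{equation}\label{A}
  \hat A_{nm}=\coth\tfrac{|\omega|}{2}\,\big(q^{|n-m|}-q^{n+m}\big)\,,
  \qquad
  \hat f_1\,(\hat A_{n-1,m}+\hat A_{n+1,m})=\hat A_{nm}-\delta_{nm}\,.
\end{equation}
Together with $\int f_1=1/2$, this proves~(\ref{id1}).

For $\alpha,\beta\geq0$ the transform of
$\log|(x+i\beta/2)/(x+i\alpha/2)|$ is $\pi(q^\alpha-q^\beta)/|\omega|$.
By~(\ref{ideal}), a string of length~$m$ centred at~$0$
contributes to $\log|\fa^\lambda_{n/2}|$ a function with the transform
$$
  \frac{\pi}{|\omega|}\big(q^{|n-m-1|}+q^{|n-m+1|}-q^{n+m-1}-q^{n+m+1}\big)
  =\hat f_3\,(\hat A_{n-1,m}+\hat A_{n+1,m})\,.
$$
The exponential contributes $-nL/2$.
Since $\int f_3=\pi/2$, we get~(\ref{id2}).

By~(\ref{A}), for $\omega\neq0$ the matrix $(\hat A_{nm})_{n,m\geq1}$
is the inverse in~$\ell^2$ of a positive tridiagonal matrix
of norm at most $1+2\hat f_1$. Hence
$\hat A-1\geq-2\hat f_1/(1+2\hat f_1)=-\hat f_2$.
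We apply this to the vector with entries
$\sum_{n_a=n}\xi_ae^{i\omega\lambda_a}$ and integrate over~$\omega$:
\begin{align*}
  \sum_{a,b}\Theta_{n_an_b}'(\lambda_a-\lambda_b)\,\xi_a\xi_b
  &\geq-2\pi\sum_{n_a=n_b}f_2(\lambda_a-\lambda_b)\,\xi_a\xi_b\\
  &\geq-\sum_a\xi_a^2\;f_2*(Z_{n_a}'-2\pi\sigma_{n_a})(\lambda_a)\,.
\end{align*}
The last step uses $2\xi_a\xi_b\leq\xi_a^2+\xi_b^2$.
Now (\ref{id3}) follows from~(\ref{id1}) and $f_1-f_2*f_1=f_2/2$.
\end{proof}

The exclusion principle for the quantum numbers makes~$\sigma_n$
almost positive, and the bound on the density makes it large.

\begin{Lemma}\label{Lem.positive}
Let $\lambda$ be a regular solution of~(\ref{BT}) and $R:=\pi(2D+1)$.
If $f\geq0$ is bounded, integrable, even
and non-increasing on $[0,\infty)$, then
$$
  f*\sigma_n\geq f(R)\,L-f(0)\qquad\mbox{for all } n\geq1\,.
$$
\end{Lemma}
\begin{proof}
If a bounded interval~$X$ contains $p$ centres of length~$n$,
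the increasing function~$Z_n$ grows by at least $2\pi(p-1)$ on~$X$.
Thus $\sigma_n(X)\geq-1$.
The positive measure $A_{nm}$ has mass $2\min(n,m)$,
so~(\ref{sigma}) also gives $\sigma_n(X)\geq L|X|/2\pi-2N$,
which is at least~$L$ if $|X|\geq2R$.
It remains to insert these bounds into
$f*\sigma_n(x)=\int_0^{f(0)}\sigma_n(\{f(x-\cdot)>h\})\,dh$.
\end{proof}

We apply Lemma~\ref{Lem.positive} to $f_1$, $f_2$ and
$\min(f_3,f_3(\rho))$, where
$$
  \rho:=L^{-5},\qquad f_3(\rho)=O(\log L)\,.
$$
At a point whose distance from all centres is at least~$\rho$,
this truncation can only decrease $f_3*\sigma_n$.
By Lemma~\ref{Lem.holes}, every regular solution therefore satisfies
\begin{equation}\label{apriori}
  Z_n'\geq cL\,,\qquad G\geq cL\,,\qquad
  |\fa^\lambda_{n/2}(x)|\leq L^C e^{-f_3(R)L}
\end{equation}
for all $n\geq1$ and all real~$x$ with $\min_a|x-\lambda_a|\geq\rho$.

Now fix $N$ and~$\conf$, and let $L$ vary in $[L_*,\infty)$,
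where $L_*:=\max(L_0,N/D)$.
By~(\ref{crude}) and~(\ref{apriori}), the regular solutions
form an open and closed subset of the set of all real solutions $(L,\lambda)$.
They are bounded, because the $\Theta_{nm}$ are,
and $G$ is invertible at each of them.
They thus form a covering of $[L_*,\infty)$.
For $L>16N$ the map~$\mathcal{Z}$ is the gradient
of a uniformly convex function,
so there is exactly one real solution, and it is regular by~(\ref{crude}).
The covering has one sheet, and we conclude:

\begin{Proposition}\label{Prop.ideal}
For $L\geq L_*$, each configuration has exactly one regular solution.
It is continuous in~$L$ and satisfies~(\ref{apriori}).
\end{Proposition}

\section{The deviations}\label{Sec.dev}

The individual Bethe equations are singular at ideal strings.
We use instead the functions
$$
  T_{l,j}:=\frac{Q_l}{Q_j}\,
  \big(1+\fa_j+\fa_j\fa_{j-1}+\dots+\fa_j\fa_{j-1}\cdots\fa_{l+1}\big)\,,
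  \qquad j-l\in\{0,1,2,\dots\}\,,
$$
familiar as eigenvalues of fused transfer matrices~\cite{KR}.
Thus $T_{j,j}=1$ and $T_{j-1,j}=t_j$; we also put $T_{j+1,j}:=0$.
The sums~$S_l$ in the parentheses satisfy
$S_{l-1}-S_l=\fa_l(S_l-S_{l+1})$. Hence, for any monic~$Q$,
\begin{equation}\label{fusion}
  T_{l-1,j}=t_l\,T_{l,j}-e^{i(u+il)L}\,T_{l+1,j}\,.
\end{equation}
In particular, all $T_{l,j}$ are entire if $Q$ is a Bethe polynomial.

\begin{Proposition}\label{Prop.dev}
Let $Q$ be a Bethe polynomial and $\lambda=\lambda(\conf)$.
If $\dist(Q,Q^\lambda)\leq L^{-10}$, then $\dist(Q,Q^\lambda)$ is negligible.
\end{Proposition}
\begin{proof}
\emph{Step 1: estimates on contours.}
Let $U$ be a component of the union of the open discs of radius~$\rho$
about the centres.
It is symmetric about the real axis,
and its diameter and perimeter are $O(L^{-4})$.
By~(\ref{crude}), centres of the same length~$n$
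are at least $2\pi/(nL)\geq2\pi/(DL^2)$ apart.
So $U$ contains at most one centre of each length.

Let $u\in\partial U$, let $x$ be a real point of~$\partial U$,
and let $y\in\{\frac12,1,\frac32,\dots\}$.
Compare the linear factors of $\fa_y^\lambda$ in~(\ref{ideal})
at~$u$ and at~$x$.
Their ratios are $1+O(L^{-2})$, with at most two exceptions.
These come from centres of length $2y\pm1$ closer to~$x$ than $\pi/(DL^2)$,
and for them $|x-\lambda_b|\leq(1+2N)|u-\lambda_b|$.
By~(\ref{apriori}), $\fa_y^\lambda(u)$ is negligible.

On $\partial U$ we have $Q_y=Q_y^\lambda\,(1+O(L^{-4}))$
for all $y\in\frac12\Int$.
Also $\overline{\fa(u)}=1/\fa(\bar u)$, because $Q$ is real.
So there is a negligible~$\varepsilon>0$ with
$$
  |\fa_y|\leq\varepsilon\,,\qquad|\fa_{-y}|^{-1}\leq\varepsilon
  \qquad\mbox{on } \partial U \mbox{ for all } y\geq\tfrac12\,.
$$
Let $n=2s+1\leq N+2$. By~(\ref{ideal}), $|F^{(n)}|\leq2$ on~$\partial U$.
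For $-s\leq l<s$, the product $\fa_s\cdots\fa_{l+1}$
either has only positive indices,
or equals $F^{(n)}/(\fa_l\cdots\fa_{-s})$ with only negative ones.
Consequently, on~$\partial U$,
\begin{equation}\label{star}
  T_{-s,s}=\frac{Q_{-s}}{Q_s}\big(1+O(N\varepsilon)\big)\,,\qquad
  T_{-s-1,s}=\frac{Q_{-s-1}}{Q_s}\big(1+F^{(n)}+O(N\varepsilon)\big)\,.
\end{equation}

\emph{Step 2: new centres.}
Let $m_y$ be the number of zeros of~$Q_y$ in~$U$, and $\Sigma_y$ their sum.
Then $m_y$ is the number of ideal strings centred in~$U$
which have a root at height~$y$.
For $y\geq\frac12$ we apply the argument principle to
$t_y=(1+\fa_y)Q_{y-1}/Q_y$.
This function has $m_{y-1}-m_y$ zeros in~$U$.
That is, it has one zero, which we call~$\mu_a$,
if $U$ contains a centre~$\lambda_a$ with $n_a=2y-1$,
and no zero otherwise.
Integrating $u\,t_y'/t_y$ over~$\partial U$, we find for $n_a=2s+1$ that
$$
  \mu_a=\Sigma_s-\Sigma_{s+1}+O(\varepsilon)=\lambda_a+O(L^{-9})\,.
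$$
By~(\ref{star}) and $m_{-s}=m_s$, the entire function $T_{-s,s}$
has no zeros in~$U$.
The same integration then gives $\Sigma_{-s}-\Sigma_s=O(N\varepsilon)$,
and likewise with $s+1$ in place of~$s$.
Since $\Sigma_{-y}=\overline{\Sigma_y}$,
it follows that $\Im\mu_a$ is negligible.

\emph{Step 3: the roots.}
For $y\geq\frac12$ put
$$
  X_y:=\frac{1}{1+\fa_y}=\frac{Q_{y-1}}{t_yQ_y}\,,\qquad
  \fb_y:=\frac{e^{i(u+iy)L}}{t_y\,t_{y+1}}
  =\frac{\fa_y}{(1+\fa_y)(1+\fa_{y+1})}\,.
$$
These functions obey the continued fraction relation
$X_y=1-\fb_y/X_{y+1}$.
The function~$\fb_y$ is bounded by~$2\varepsilon$ on~$\partial U$
and has at most two poles in~$U$, counted with multiplicity,
both among the~$\mu_a$.
Let $B\subset U$ be the union of the open discs
of radius $3\sqrt\varepsilon$ about the $\mu_a\in U$.
Multiplying~$\fb_y$ by the linear factors which cancel its poles
and using the maximum principle,
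we get $|\fb_y|\leq2/9$ on $U\setminus B$.
As $y\to\infty$, $X_y\to1$ uniformly on~$U$.
Downward induction now yields
$$
  |X_y-1|\leq\tfrac12\qquad\mbox{on } U\setminus B
  \mbox{ for all } y\geq\tfrac12\,.
$$
Hence $Q_{y-1}$ and $t_yQ_y$ have the same zeros in $U\setminus B$,
and the same number of zeros in each component~$B'$ of~$B$.
For large~$y$, $Q_y$ has no zeros in~$U$.
So for every $y\geq0$ the zeros of~$Q_y$ in~$U$ lie in~$B$.
Their number in~$B'$ is the number of strings with $\mu_a\in B'$
which have a root at height~$y$.
The diameter of~$B'$ is at most $6N\sqrt\varepsilon$.
We treat all components~$U$ in this way,
replace each~$\mu_a$ by its real part,
and use complex conjugation for $y<0$.
The result is that $\dist(Q,Q^\mu)$ is negligible.

\emph{Step 4: the equations for the centres.}
Let $\lambda_a\in U$ and $n_a=n=2s+1$. The function
\begin{equation}\label{h}
  h:=T_{-s-1,s}\;Q^\mu_s\big/Q^\mu_{-s-1}
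\end{equation}
is holomorphic in~$U$ and vanishes at~$\mu_a$.
By~(\ref{star}), (\ref{ideal}) and Step~3, the difference
$h-1-(-1)^{M_n}e^{iZ_n^\mu}$ is negligible on~$\partial U$,
and therefore at~$\mu_a$.
Thus $\mathcal{Z}_a(\mu)$ is negligibly close to $2\pi(I_a+\Int)$.
As $\mu_b-\lambda_b=O(L^{-9})$ for all~$b$,
the nearest point of this set is $2\pi I_a=\mathcal{Z}_a(\lambda)$.
By~(\ref{crude}) and~(\ref{apriori}), $G\geq cL/2$
on the segment from $\lambda$ to~$\mu$.
Hence $\mu-\lambda$ is negligible.
\end{proof}

\section{The dilute limit}\label{Sec.dilute}

We now fix~$N$ and let $L\to\infty$.
No uniformity in~$N$ or in the state is needed here.

\begin{Lemma}\label{Lem.all}
For each branch there are arbitrarily large~$L$ at which
$\dist(Q(L),Q^{\lambda(\conf)})\leq L^{-10}$
for some configuration~$\conf$.
\end{Lemma}
\begin{proof}
We take a sequence $L\to\infty$ and pass to subsequences freely.
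In this proof, \emph{small} means $O(e^{-cL})$ for some $c>0$.
We may assume that each $\Im k_p$ converges in $[-\infty,\infty]$,
and that the distance $d_{pq}$ of $k_p-k_q$ from~$i\Int$
is either small or at least $e^{-o(L)}$.
Smallness of~$d_{pq}$ divides the roots into classes.
Choose $r=e^{-o(L)}$ with $r\leq1/L$
and $3r\leq d_{pq}$ for roots in different classes.

Let $z$ be one of the roots and $y:=\lim\Im z$.
For $l\in\Int$ let $m_l$ be the number of zeros of~$Q_l$
in the disc $|u-z|<r$.
We may assume that each~$m_l$ is eventually constant.
Then $m_0\geq1$ and $\sum m_l\leq N$.
On the boundary of the disc we have $|Q_l/Q_j|=e^{o(L)}$ for fixed $l,j$,
and hence $|\fa_j|=e^{-L(\Im z+j)+o(L)}$.
If $l<j$ and $2y+l+j>-1$, all terms but the first
in the sum defining $T_{l,j}$ are small.
Since $T_{l,j}$ is entire, the argument principle gives the first
of the following implications for $l<j$;
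the second follows by complex conjugation:
$$
  2y+l+j>-1\ \Rightarrow\ m_l\geq m_j\,,\qquad
  2y+l+j<1\ \Rightarrow\ m_l\leq m_j\,.
$$
This excludes $y=\pm\infty$
and shows that $m_l=m_j$ whenever $|2y+l+j|<1$.
If $2y\notin\Int$, the last condition holds
for two consecutive values of $l+j$.
Then $m_l$ would be independent of~$l$, which is impossible.
So $2y\in\Int$, and $m_l$ is a non-increasing function of $|y+l|$.
Up to small errors, the class of~$z$ is therefore a union of strings
with the common complex centre $z-iy$, whose imaginary part tends to zero.

Let $\mu=(\mu_a)$ be the centres obtained from all classes,
so that $\dist(Q,Q^\mu)$ is small. Let $n_a=n=2s+1$.
On the circle $|u-\mu_a|=r$ we have $|F^{(n)}|=e^{o(L)}$, and
$$
  |\fa_s\cdots\fa_{l+1}|=e^{-L[s(s+1)-l(l+1)]/2+o(L)}
$$
is small for $-s\leq l<s$.
Hence the function~(\ref{h}) differs from $1+(-1)^{M_n}e^{iZ_n^\mu}$
by a small amount on this circle.
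By Cauchy's estimates, the same is true of the values
and the first derivatives at~$\mu_a$.
The order of vanishing of~$h$ at~$\mu_a$
is at least the number of strings of length~$n$ in the class.
Since $(Z_n^\mu)'=nL+O(1)$, this number is one, and
$$
  \mathcal{Z}_a(\mu)-2\pi I_a\quad\mbox{is small for some }
  I_a\in\Int+\tfrac12(M_n-1)\,.
$$
Now $\Im\mathcal{Z}_a(\mu)=n_aL\,\Im\mu_a+O(\max_b|\Im\mu_b|)$.
So all $\Im\mu_a$ are small, and we may take~$\mu$ real.
Two strings of the same length lie in different classes,
so their centres are at least~$r$ apart.
By~(\ref{crude}) their quantum numbers are different.
Thus the pairs $(n_a,I_a)$ form a configuration~$\conf$,
possibly depending on~$L$.
Finally, $G\geq L-16N$ implies that $\mu-\lambda(\conf)$ is small.
\end{proof}

It remains to count the branches. Fix a configuration~$\conf$.
By~(\ref{BT}), $\lambda(\conf)=O(1/L)$, and then
$L\lambda_a\to v_a:=2\pi I_a/n_a$.
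For $y\in\frac12\Int$ let
$$
  q_y^0(v):=\prod(v-v_a)\,,\qquad m_y:=\deg q^0_y\,,
$$
where the product is over the strings with a root at height~$y$.
(The subscript of~$q$ is a label, not a shift.)
We say that a branch has \emph{type}~$\conf$ if, for large~$L$,
\begin{equation}\label{factor}
  Q(u)=\prod_yL^{-m_y}\,q_y\big(L(u-iy)\big)
\end{equation}
with monic polynomials $q_y\to q_y^0$.
The quotients $q_y^0/q_{y+1}^0$, $y\geq0$, determine~$\conf$,
so a branch has at most one type.

\begin{Lemma}\label{Lem.one}
There is exactly one branch of each type.
\end{Lemma}
\begin{proof}
Consider all polynomials~(\ref{factor}) with $q=(q_y)$ near~$q^0$.
Put $u=\eta v$ with $\eta:=1/L$,
and let $v$ vary in a fixed open disc~$\mathbb{D}$ containing all~$v_a$.
Then $Q_y=\eta^{m_y}q_yw_y$, where $w_y$ is a polynomial in $(\eta,v,q)$
which for $\eta=0$ equals the non-zero constant
$\prod_{y'\neq y}(iy-iy')^{m_{y'}}$. Hence
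$$
  \fa_y=\epsilon_y\,e^{iv}\,\frac{w_{y+1}\,q_{y+1}}{w_{y-1}\,q_{y-1}}\,,
  \qquad
  \epsilon_y:=e^{-yL}L^{m_{y-1}-m_{y+1}}=1/\epsilon_{-y}\,.
$$
Let $\mathcal{T}_{l,j}$ be $T_{l,j}$ with the prefactor $Q_l/Q_j$
replaced by $q_l/q_j$.
The two differ by a holomorphic factor without zeros in~$\mathbb{D}$.
We consider the system
\begin{equation}\label{system}
  \oint_{\partial\mathbb{D}}v^p\,\mathcal{T}_{y-1,y}\,dv=0\quad(y>0)\,,
  \qquad
  \oint_{\partial\mathbb{D}}v^p\,\mathcal{T}_{-y-1,y}\,dv=0\quad(y\geq0)\,,
\end{equation}
where $0\leq p<m_y$.
These are $N$ equations for the $N$ coefficients of~$q$.
We shall use the following fact:
if $f$ is holomorphic and $g$ is monic of degree~$m$
with roots in~$\mathbb{D}$, then the first $m$ moments of $f/g$ vanish
if and only if $g$ divides~$f$.

The left hand sides of~(\ref{system}) are holomorphic in $q$, $\eta$
and the $\epsilon_y$ with $y>0$,
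regarded as independent variables near $(q^0,0,0)$.
Let $y\geq0$ and $n=2y+1$.
For $\eta=0$ we have $w_{-y}=(-1)^{N-m_y}w_y$, while $m_y-m_{y+1}=M_n$.
So, when $\eta$ and these~$\epsilon_y$ vanish,
$$
  \mathcal{T}_{-y,y}=\frac{q_{-y}}{q_y}\,,\qquad
  \mathcal{T}_{-y-1,y}=\frac{q_{-y-1}}{q_y}
  +(-1)^{M_n}e^{inv}\,\frac{q_{y+1}}{q_{-y}}\,,
$$
and $\mathcal{T}_{y-1,y}=q_{y-1}/q_y$ for $y>0$.
The first half of~(\ref{system}) then says that $q_{-1/2}=q_{1/2}$
and $q_y=P_n\,q_{y+1}$ with monic polynomials~$P_n$.
If $q_{-y}=q_y$ is already known, the second half says that
$P_nq_{y+1}$ divides $q_{-y-1}+(-1)^{M_n}e^{inv}q_{y+1}$.
This is equivalent to
$$
  q_{-y-1}=q_{y+1}\qquad\mbox{and}\qquad
  P_n\ \mbox{ divides }\ 1+(-1)^{M_n}e^{inv}\,.
$$
In particular, $q^0$ is a solution.
This induction on~$y$ uses only division by monic polynomials,
so it is equally valid over the ring $\Com[\zeta]/(\zeta^2)$,
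that is, for first order variations of~$q^0$.
The zeros of $1\pm e^{inv}$ are simple,
so the variations of all~$P_n$, and hence of all~$q_y$, vanish.
The Jacobian of~(\ref{system}) is thus invertible.
By the implicit function theorem, for large~$L$ the system
has exactly one solution in a fixed neighbourhood of~$q^0$.
This solution is continuous in~$L$ and tends to~$q^0$.

A Bethe polynomial of the form~(\ref{factor}) satisfies~(\ref{system}),
because its $T_{l,j}$ are entire.
Conversely, let $q$ be the solution just found.
Then $t_y$ is holomorphic for $v\in\mathbb{D}$ and all $y\geq0$.
Let $y>0$, and suppose that this is known for all heights above~$-y$.
By~(\ref{fusion}), $T_{-y,y}$ and $T_{-y+1,y}$ are holomorphic.
The former has no zeros,
since $\mathcal{T}_{-y,y}$ is close to~$1$ on~$\partial\mathbb{D}$.
The relation
$$
  T_{-y-1,y}=t_{-y}\,T_{-y,y}-e^{i(u-iy)L}\,T_{-y+1,y}
$$
shows that $q_{-y}T_{-y-1,y}$ is holomorphic.
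By~(\ref{system}), so is $T_{-y-1,y}$, and therefore so is~$t_{-y}$.
Thus $t$ has no pole at any root of~$Q$, and $Q$ is a Bethe polynomial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm}]
The statement on regular solutions is Proposition~\ref{Prop.ideal}.
Let $e^{-\gamma L}$ be the bound supplied by Proposition~\ref{Prop.dev},
and increase~$L_0$ so that $e^{-\gamma L}<L^{-10}$ for $L\geq L_0$.
Fix~$N$, a branch and a configuration~$\conf$. The set
$$
  \big\{L\geq L_* \ \big|\ \dist(Q(L),Q^{\lambda(\conf)})\leq L^{-10}\big\}
$$
is closed in $[L_*,\infty)$ by continuity,
and open by Proposition~\ref{Prop.dev}.
By Lemma~\ref{Lem.all} it is non-empty for some~$\conf$.
For this~$\conf$ it is the whole half-line,
so the branch satisfies~(\ref{main}) for all $L\geq L_*$.
In particular, the branch has type~$\conf$.
By Lemma~\ref{Lem.one}, the type is a bijection
between branches and configurations.
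By Proposition~\ref{Prop.spectrum}, at each~$L$ the branches give
every Bethe polynomial exactly once,
and the wave functions form an orthogonal basis.
\end{proof}

\section{Concluding remarks}\label{Sec.end}

\subsection{The rate}
Apart from the square root in Step~3,
the proof of Proposition~\ref{Prop.dev} loses only powers of~$L$.
Hence Theorem~\ref{Thm} holds with any
$$
  \gamma<\tfrac12\log\coth\big(\pi^2(2D+1)/2\big)\,.
$$
We do not expect this value to be optimal.
The exponential form of~(\ref{main}) is optimal, however.
For $N=2$, the string with $I=0$ has the roots $\pm iy$,
where $e^{-yL}=(2y-1)/(2y+1)$.
So $y-\frac12\sim e^{-L/2}$, and no $\gamma>\frac12$ is possible.

\subsection{Short circles}
A lower bound on~$L$ is necessary.
Let $N=2$ and $L<4$.
The equation $xL=2\arctan2x$ then has a solution $x>0$,
and $\pi/L\pm x$ are the roots of a Bethe polynomial.
They are real and distinct, but both have the quantum number~$\frac12$,
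so these quantum numbers do not form a configuration.

\subsection{Other models}
Lemma~\ref{Lem.positive} rests on the fact that the free counting function
$nLx$ grows at the same rate along the whole real axis.
A number of holes proportional to~$L$ is therefore found
within a bounded distance of any point.
The Heisenberg chain lacks this property at large rapidities,
which is where the exceptions of~\cite{EKS} occur.
For the attractive gas on an interval with Robin ends,
one would also have to allow for strings bound to the ends.
We have not treated that case.

\end{document}
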